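\documentclass[10pt]{amsart}

\usepackage{amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cZ{\mathcal Z}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\newcommand\bA{\mathbb A}
\newcommand\bP{\mathbb P}
\newcommand\bZ{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Gorenstein terminal singularities that are not rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Rings in this paper are commutative and Noetherian, and $k$ is an algebraically closed field of characteristic $p>0$. In characteristic zero, rational singularities can be recognized in two ways that avoid the cohomology of a resolution. One uses parameter ideals: by theorems of K.~E.~Smith and N.~Hara, a singularity is rational exactly when it is of F--rational type, \cite{Sm, Ha}. F--rationality can in turn be tested on a single system of parameters, see \cite[Theorem 4.2]{HH} for equidimensional rings and A.~K.~Singh's version with NE closure, \cite{Si}, for all excellent local rings. The other uses discrepancies: by the work of R.~Elkik, \cite{El}, canonical singularities are rational, and a Gorenstein singularity is rational exactly when it is canonical. Both descriptions depend on the Grauert--Riemenschneider vanishing theorem.

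\medskip

In characteristic $p$, canonical and terminal singularities can fail to be Cohen--Macaulay, see \cite{Ko3, To, Ya, Po}. J.~Baudin, T.~Kawakami and L.~R\"osler note that the known klt counterexamples to Grauert--Riemenschneider vanishing all have this defect, and they ask whether the vanishing holds for {\it Cohen--Macaulay}\/ klt singularities, \cite[\S1]{BKR}. This is the same as asking whether such singularities are rational. They prove that they are in dimension three; for klt threefolds with $p>5$ see also \cite{HW, ABL}. An affirmative answer in all dimensions had been announced by S.~Kov\'acs in the preprint \cite{Ko2}, and is quoted in \cite{HW}. That approach replaces resolutions by Macaulayfications, for which the vanishing of higher direct images can fail, see \cite{IY}. The related question whether pseudo--rational singularities are rational is recorded as open in \cite{Ba}.

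\medskip

We answer the question of Baudin, Kawakami and R\"osler in the negative, and the answer does not change if Cohen--Macaulay is strengthened to Gorenstein and klt to terminal. {\it For every prime $p$ there is a Gorenstein terminal variety $X$ over $k$, with a projective resolution $\varphi:Y\to X$, such that $R^i\varphi_*\cO_Y\ne0$ for some $i>0$. Grauert--Riemenschneider vanishing fails for $\varphi$.}\/ This is Theorem \ref{main}. A second form of the construction shows that the two descriptions above do not suffice even in combination: a variety can be both terminal and F--rational without having rational singularities, Theorem \ref{frat}.

\medskip

The construction starts from the quotient of projective space by the vector field $\sum u^2\,\partial/\partial u$. This is a Fano variety on which Kodaira vanishing fails, in a way that can be computed exactly. After dividing further by a cyclic permutation of the variables, we find a polarization none of whose multiples has intermediate cohomology. The cone for this polarization is Cohen--Macaulay, and so is a suitable divisor in it. We make the divisor singular along a subvariety of codimension two in the exceptional locus of the cone. The normal bundle of that subvariety then brings one of the line bundles violating Kodaira vanishing into the cohomology of the resolution.

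\medskip

Quotients by $\alpha_p$ were used by Q.~Posva, \cite{Po}, to produce terminal singularities that are not Cohen--Macaulay. The acyclicity property of $u^2\,\partial/\partial u$ that we need appears in the work of M.~Khovanov and Y.~Qi, \cite{KQ}.

\section{Notation and terminology}

A {\it resolution}\/ of a variety $X$ over $k$ is a proper birational morphism $\varphi:Y\to X$ with $Y$ smooth. A normal variety with a resolution has {\it rational singularities}\/ if it is Cohen--Macaulay and $R^i\varphi_*\cO_Y=0$ for $i>0$. It satisfies {\it Grauert--Riemenschneider vanishing}\/ if $R^i\varphi_*\omega_Y=0$ for $i>0$. It is {\it terminal}\/ if $K_X$ is $\mathbb Q$--Cartier and every exceptional divisor has positive coefficient in $K_Y-\varphi^*K_X$; it is enough to check this on one resolution. A ring is {\it F--rational}\/ if its parameter ideals are tightly closed. We write $0^*$ for the tight closure of zero in the top local cohomology module of a local ring.

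\medskip

By an {\it orbifold}\/ we mean a quotient stack $[V/T]$, where $V$ is a smooth quasi--affine variety and $T$ is a smooth diagonalizable group acting with finite stabilizers, trivial at the general point. A sheaf on it is an equivariant sheaf on $V$, and its cohomology is the invariant part of the cohomology on $V$. Our orbifolds have quasi--projective coarse spaces. We always write $\pi$ for the map to the coarse space; the functor $\pi_*$ is exact. Near a point with stabilizer $\mu$, and \'etale locally on the coarse space, an orbifold has the form $[\bA^N/\mu]$ with $\mu$ acting diagonally, see \cite{AOV, Be}. We call this a {\it chart}. In a chart a line bundle is given by a character of $\mu$. Sections of line bundles which vanish at the point with independent differentials may be taken among the coordinates. Line bundles on orbifolds are written additively.

\medskip

The following known results will be used.

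\begin{thm}\label{known}
\

\noindent $(1)$\quad The sheaves $R^i\varphi_*\cO_Y$ and $R^i\varphi_*\omega_Y$ do not depend on the resolution $\varphi:Y\to X$.

\noindent $(2)$\quad A variety which is \'etale locally a normal toric variety has a projective resolution, and has rational singularities.

\noindent $(3)$\quad Let $I\subseteq k[z_1,\dots,z_N]$ be a nonzero module over the ring of $\mu$--invariants, spanned by monomials of one character $\chi$. Let $Z'\to\bA^N/\mu$ be a proper birational toric morphism such that $I$ generates an invertible sheaf $\cF$ on $Z'$. Let $\Delta\subset\mathbb R^N$ be the standard simplex, and put $b(v)=\min\{\langle\beta,v\rangle: z^\beta\in I\}$. Then $H^i(Z',\cF^{-1})$ is graded by the Laurent monomials $z^\alpha$ of character $-\chi$, with components
$$
\widetilde H^{\,i-1}\big(\{v\in\Delta:\langle\alpha,v\rangle+b(v)<0\},\,k\big).
$$
Restriction to a toric open subset corresponds to intersecting with the support of its fan.

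\noindent $(4)$\quad Let $R$ be a Cohen--Macaulay local domain, essentially of finite type over $k$. Then $0^*$ is stable under Frobenius, and it is zero if and only if $R$ is F--rational. It has finite length if $R$ is F--rational on the punctured spectrum. If $R/xR$ is F--rational for some $x\neq0$ in the maximal ideal, so is $R$. If $R$ is Gorenstein and F--rational, it is strongly F--regular. The F--rational locus of a variety is open.
\end{thm}

\begin{proof}
(1) is proved in \cite{CR}. The resolution in (2) is constructed in \cite{Wl}, see also \cite{Be}. Rationality then follows from (1) and the toric case. For the toric case, and for (3), see \cite[\S3.5]{Fu}. For (4) see \cite{HH, Sm2, Sm, Ve}.
\end{proof}

\section{A quotient of projective space}

Fix a prime $\ell>2p$ and a primitive $\ell\,$th root of unity $\zeta\in k$. Let $n=\ell\nu$, where $\nu\ge2$ will be chosen later, and let
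$$
S=k[\,u_{a,i}:1\le a\le\nu,\ i\in\bZ/\ell\,]
$$
with its standard grading and homogeneous maximal ideal $\fm$. Let $\gamma$ be the automorphism $u_{a,i}\mapsto u_{a,i+1}$. For $\chi\in\bZ/\ell$, we write $S^\chi$ for the eigenspace of $\gamma$ with eigenvalue $\zeta^\chi$. Consider the derivation
$$
\delta=\sum_{a,i}u_{a,i}^2\,\frac{\partial}{\partial u_{a,i}}.
$$
It has degree one and commutes with $\gamma$. For a variable $u$ we have $\delta^m(u)=m!\,u^{m+1}$, and so $\delta^p=0$. Thus $\delta$ defines an action of $\alpha_p$, which is free on $\widetilde U=\bA^n\setminus\{0\}$. Let $q:\widetilde U\to U$ be the quotient. It is flat of degree $p$, so $U$ is smooth. The grading and $\gamma$ give an action of $T=\mathbb G_m\times\bZ/\ell$ on $U$, and we put
$$
\cP=[U/T].
$$
Its coarse space $P$ is the Proj of the ring of invariants of $\delta$ and $\gamma$, a projective variety of dimension $n-1$. Let $\Sigma\subset\bP^{n-1}$ be the finite set of points all of whose coordinates are $0$ or $1$.

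\begin{lem}\label{stab}
The stabilizers of $\cP$ have order dividing $p\ell$, and they are trivial outside a closed set of dimension at most $\nu-1$. At a point outside the image of $\Sigma$, a nontrivial stabilizer has order $\ell$, and each of its nontrivial characters occurs at least $\nu-1$ times among the coordinates of a chart.
\end{lem}

\begin{proof}
Let $x\in\widetilde U$, and let $\mu\subset T$ be the stabilizer of $q(x)$. The $p\,$th powers of the variables are functions on $U$, so $\mu\cap\mathbb G_m\subseteq\mu_p$. Equality holds if and only if the Euler vector at $x$ lies in the kernel of $dq$. This kernel is spanned by $\delta$, so equality means that $[x]\in\Sigma$. The image of $\mu$ in $\bZ/\ell$ is nontrivial if and only if $\gamma$ fixes $[x]$, and the fixed locus of $\gamma$ consists of $\ell$ copies of $\bP^{\nu-1}$.

If $\mu$ has order $\ell$, each of its characters occurs $\nu$ times in $T_x\widetilde U$. The space $T_{q(x)}U$ contains $T_x\widetilde U/k\delta$, and passing to a chart removes only a copy of the trivial character.
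\end{proof}

\begin{defn}
Let $c$ be a $\gamma$--invariant linear form with coefficients in $\mathbb F_p$, and put $\delta_c=\delta+c$. There is a monomial $w$ with $\delta w=cw$. Multiplication by $w$ identifies $\delta_c$ on $S$ with $\delta$ on $wS$, so $\delta_c^p=0$. Hence the kernel of $\delta_c$ on $\cO_{\widetilde U}$ is a line bundle on $U$, whose pullback is $\cO_{\widetilde U}$. For $m\in\bZ$ and $\chi\in\bZ/\ell$, we let $L(m,c,\chi)$ be the line bundle on $\cP$ whose local sections are the functions $g$ on $\widetilde U$ with
$$
\deg g=m,\qquad\delta_cg=0,\qquad\gamma g=\zeta^\chi g.
$$
We call $m$ its {\it degree}.
\end{defn}

These line bundles are additive in $(m,c,\chi)$. In particular $p\ell\,L(m,c,\chi)=L(p\ell m,0,0)$, which for $m>0$ comes from an ample line bundle on $P$. We shall need the elements
$$
\kappa=2\sum_{a,i}u_{a,i},\qquad c_1=\sum_iu_{1,i},\qquad\theta=\prod_iu_{1,i}.
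$$
Here $\kappa$ is the divergence of $\delta$, and $\delta\theta=c_1\theta$.

\begin{lem}\label{canonical}
The canonical bundle of $\cP$ is $K_\cP=L(p-1-n,\kappa,0)$. For a line bundle $L$, the spaces $H^i(\cP,L)$ and $H^{n-1-i}(\cP,K_\cP-L)$ are dual.
\end{lem}

\begin{proof}
We have $\omega_{\widetilde U}=q^*\omega_U\otimes\mathcal Hom_{\cO_U}(\cO_{\widetilde U},\cO_U)$. The last factor is freely generated by $\delta^{p-1}$, which is invariant under $\alpha_p$ and $\gamma$, and has degree $p-1$. Let $du$ be the standard volume form. It has degree $n$, and it is fixed by $\gamma$ since $\ell$ is odd. A form $g\,du$ is $\alpha_p$--invariant exactly when $\delta_\kappa g=0$. This gives the formula.

The variety $P$ is Cohen--Macaulay, and $\pi_*L$ is a maximal Cohen--Macaulay sheaf. The reflexive sheaves $\mathcal Hom(\pi_*L,\omega_P)$ and $\pi_*(K_\cP-L)$ agree in codimension one by Lemma \ref{stab}, so they are equal. Now apply Serre duality on $P$.
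\end{proof}

\begin{lem}\label{cohom}
\

\noindent $(1)$\quad Suppose that $0<i<n-1$, or that $i=n-1$ and $m>-n$. Then $H^i(\cP,L(m,0,\chi))$ is one--dimensional if $\chi=0$ and $(i,m)$ equals $(2j,-pj)$ or $(2j+1,-pj-1)$ for some $j$. Otherwise it is zero.

\noindent $(2)$\quad We have $H^i(\cP,L(m,c_1,\chi))=0$ for $0<i<n-1$. The natural map $H^{n-1}(\cP,L(m,c_1,\chi))\to H^n_\fm(S)_m$ is injective.
\end{lem}

\begin{proof}
Since $q$ is an $\alpha_p$--torsor, the complex of sheaves $\cO_{\widetilde U}\to\cO_{\widetilde U}\to\cdots$, with maps alternately $\delta_c$ and $\delta_c^{p-1}$, is a resolution of $\ker\delta_c$. The relevant eigenspace of its complex of global sections is
$$
C:\qquad S^\chi_m\xrightarrow{\ \delta_c\ }S^\chi_{m+1}\xrightarrow{\ \delta_c^{p-1}\ }S^\chi_{m+p}\xrightarrow{\ \delta_c\ }S^\chi_{m+p+1}\longrightarrow\cdots.
$$
The only higher cohomology of $\cO_{\widetilde U}$ is $H^n_\fm(S)$, in degree $n-1$. So for $L=L(m,c,\chi)$ we have $H^i(\cP,L)=H^i(C)$ when $i<n-1$, and an exact sequence
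$$
0\to H^{n-1}(C)\to H^{n-1}(\cP,L)\to H^n_\fm(S)_m.
$$
The last term is zero for $m>-n$.

Let $\Lambda$ be the Hopf algebra $k[\delta]/(\delta^p)$. For one variable $u$, the module $uk[u]$ is free over $\Lambda$, with basis $u,u^{p+1},u^{2p+1},\dots$. The tensor product of a free $\Lambda$--module with any $\Lambda$--module is free. Therefore $S=k\oplus\fm$ with $\fm$ free, and $\theta S$ is free. A free module contributes nothing to $H^i(C)$ for $i>0$. This proves (2). For $c=0$, it shows that $H^i(C)$ with $i>0$ is $k$ if the $i\,$th term of $C$ is $S^0_0$, and is zero otherwise. This proves (1).
\end{proof}

It is important that the bound in the next lemma does not depend on $n$.

\begin{lem}\label{generate}
Put $m_0=\ell(p^2\ell+p)+p$. If $L=L(m,c,\chi)$ with $m\ge m_0$, then $\pi_*L$ is generated by its global sections.
\end{lem}

\begin{proof}
Let $x\in\widetilde U$, and let $g$ be a section of $\pi_*L$ on an affine neighborhood of the image $\bar x\in P$. By the exactness used above, $g=\delta_c^{p-1}g'$, where $g'$ has degree $m-p+1$ and is regular along the $\gamma$--orbit of $[x]$. This orbit has at most $\ell$ points. Hence there is a form $g''\in S_{m-p+1}$ such that $g'-g''$ vanishes to order at least $p^2\ell+p$ at each of them. Let $g_1$ be the component of $\delta_c^{p-1}g''$ in $S^\chi$. It is a global section of $L$, and $g-g_1$ vanishes to order at least $p^2\ell$ at $x$.

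Since $q$ is flat with fibers of length $p$, the section $g-g_1$ vanishes to order at least $p\ell$ on $U$, and so also in a chart. The stabilizer has order at most $p\ell$, so every monomial of degree at least $p\ell$ in the chart is divisible by a nonconstant invariant monomial. Therefore $g-g_1\in\fm_{\bar x}(\pi_*L)_{\bar x}$, and Nakayama's lemma completes the proof.
\end{proof}

\section{Main results}

We first choose the numerical data. Let $d_1=p\ell$, and fix integers
$$
d_2\ge m_0,\quad d_2\equiv\ell\pmod{p\ell},\qquad d\ge m_0+4d_2,\quad d\equiv p-1\pmod\ell.
$$
Let $j$ be a multiple of $\ell$, and put
\begin{equation}\label{numbers}
h=pj+d_1+d_2-d,\qquad n=2h+d+p-1.
\end{equation}
Then $\ell$ divides $n$, as was required in the previous section. We take $j$ so large that
\begin{equation}\label{large}
h\ge p\,(d+p+\ell^2)+3(p\ell)^2.
\end{equation}
In particular $n\le3h$. On $\cP$ consider the line bundles
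$$
H=L(h,0,1),\qquad B=L(pj,0,0),\qquad D_1=L(d_1,0,0).
$$
We treat two choices for one more line bundle at the same time:
$$
\text{Case G:}\quad D_2=L(d_2,-\kappa,-1),\qquad\qquad\text{Case F:}\quad D_2=L(d_2,-c_1,0).
$$
The first will give the Gorenstein example, and the second the F--rational one. In both cases let
$$
F=B+D_1+D_2-H,
$$
which has degree $d$. By Lemma \ref{canonical} and \eqref{numbers},
\begin{equation}\label{adjoint}
e\,(K_\cP+F+2H)=0,\quad\text{where $e=1$ in Case G, and $e=p\ell$ in Case F.}
\end{equation}

\begin{lem}\label{vanish}
\

\noindent $(1)$\quad $H^i(\cP,mH)=H^i(\cP,mH-F)=0$ for $0<i<n-1$ and all $m\in\bZ$. If $m\ge0$, this holds for all $i>0$.

\noindent $(2)$\quad The line bundles $-B-D_2$ and $-B-D_1-D_2$ have no cohomology.

\noindent $(3)$\quad The only cohomology of $-B$ is $k$, in degree $2j$. The only cohomology of $-B-D_1$ is $k$, in degree $2j+2\ell$.
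\end{lem}

\begin{proof}
We have $mH=L(mh,0,m)$. For Lemma \ref{cohom} (1) to give a nonzero group, $m$ must be a negative multiple of $\ell$. But then $i\ge2(\ell h-1)/p>3h\ge n$. This proves (1) for $mH$. Part (3) follows from the same lemma, since $2(j+\ell)\le p(j+\ell)<d+h<n-1$.

In Case F, the remaining line bundles have the form $L(m',c_1,\chi)$. Those in (2) have $-n<m'<0$, and $mH-F$ has degree greater than $-n$ if $m\ge0$. So Lemma \ref{cohom} (2) applies.

In Case G we use Lemma \ref{canonical}. By \eqref{adjoint}, $mH-F=K_\cP+(m+2)H$, which gives (1). The line bundles in (2) are $K_\cP+H+D_1$ and $K_\cP+H$. Their Serre duals $-H-D_1$ and $-H$ have the form $L(m',0,-1)$ with $-n<m'<0$, and so have no cohomology by Lemma \ref{cohom} (1).
\end{proof}

Consider the graded ring and module
$$
A=\bigoplus_{m\ge0}H^0(\cP,mH),\qquad M=\bigoplus_{m\ge0}H^0(\cP,mH-F).
$$
The corresponding groups for $m<0$ are zero. By Lemma \ref{vanish} (1), $A$ is a Cohen--Macaulay ring of dimension $n$, and $M$ is a maximal Cohen--Macaulay $A$--module.

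\begin{lem}\label{center}
There is a nonempty affine open subset $W$ of the affine space $H^0(\cP,D_1)\times H^0(\cP,D_2)$ such that the zero locus $\cC\subset\cP\times W$ of the universal sections $y_1$ and $y_2$ is smooth over $k$, of codimension two.
\end{lem}

\begin{proof}
The $p\ell\,$th powers of the linear eigenforms of $\gamma$ are sections of $D_1$ with no common zero. So the universal zero locus of $y_1$ is smooth over $\cP$. The differentials of the two universal sections can therefore be dependent at a common zero $(x,y_1,y_2)$ only if $x$ is a base point of $D_2$ and $dy_2(x)=0$. We show that the pairs $(y_1,y_2)$ admitting such an $x$ are not dense.

Those for which $x$ is in the image of $\Sigma$ lie on finitely many hyperplanes $y_1(x)=0$. At any other base point, Lemma \ref{generate} shows that $D_2$ is given by a nontrivial character of the stabilizer, and that $dy_2(x)$ takes all values in the corresponding eigenspace of the cotangent space. By Lemma \ref{stab}, the equations $y_1(x)=0$ and $dy_2(x)=0$ impose at least $\nu$ independent conditions, while $x$ varies in dimension at most $\nu-1$.
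\end{proof}

Let $\cZ=\Spec_{\cP\times W}\bigoplus_{m\ge0}mH$ be the total space of $-H$ over $\cP\times W$, and let $Z$ be its coarse space. We use the same letters for line bundles on $\cP$ and for their pullbacks. The zero section of $\cZ$ is defined by the tautological section $t$ of $-H$. Since a multiple of $H$ is ample on $P$, the natural morphism
$$
Z\longrightarrow Z_0=\Spec A\times W
$$
is projective. It contracts the zero section to the product of the vertex with $W$, and it is an isomorphism elsewhere.

We regard $\cC$ as lying in the zero section. It is defined in $\cZ$ by $y_1=y_2=t=0$, and its normal bundle is $D_1\oplus D_2\oplus(-H)$. Put
$$
\fa=(y_1,y_2)^2+(t)\subset\cO_\cZ,\qquad\cI=\pi_*(\fa^2F).
$$
The sheaf $\cI$ is the sum of the subsheaves
$$
y_1^{\beta_1}y_2^{\beta_2}t^m\cdot\pi_*(F-\beta_1D_1-\beta_2D_2+mH),\qquad\beta_1+\beta_2\le4\le\beta_1+\beta_2+2m,
$$
where the direct images are taken on $\cP\times W$. These line bundles have degree at least $d-4d_2\ge m_0$. By Lemma \ref{generate}, $\cI$ is generated by finitely many global sections $f_1,\dots,f_r$. We include among them the products of $y_1y_2t$ with a basis of $H^0(\cP,B)$.

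Let $\sigma:Z'\to Z$ be the normalized blow--up of the rank one sheaf $\cI$, and let $\cF$ be the invertible sheaf on $Z'$ generated by $\cI$.

\medskip

We study $\sigma$ in a chart $[\bA^N/\mu]$ at a point of $\cZ$, with coordinates $z_1,\dots,z_N$. We take $z_3=t$ if the point is on the zero section, and also $z_1=y_1$ and $z_2=y_2$ if it is on $\cC$. Away from $\cC$ the ideal $\fa$ is the unit ideal. In every case $\cI$ is spanned by the monomials of $\fa^2$ of one character $\chi$. Thus $\sigma$ is toric in the chart, and $Z'$ is \'etale locally toric.

For $v\in\mathbb R^N_{\ge0}$ let $b(v)$ be as in Theorem \ref{known} (3), and let $v(t)$ and $v(\fa^2)$ be the orders of $t$ and $\fa^2$ for the monomial valuation $v$. Put
$$
|v|=v_1+\dots+v_N,\qquad|v|'=v_4+\dots+v_N,\qquad\epsilon(v)=v_1+v_2+v_3-v(\fa^2).
$$
At a point of $\cC$ we have $v(\fa^2)=\min(4v_1,4v_2,2v_3)$. There $\epsilon(v)\ge0$, with equality exactly when $(v_1,v_2,v_3)$ is a multiple of $(1,1,2)$. At other points $\epsilon(v)=v_1+v_2+v_3$.

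\begin{lem}\label{charts}
In each such chart the following hold.

\noindent $(1)$\quad Every character of $\mu$ is the character of three squarefree monomials in $z_4,\dots,z_N$, no two of which have a variable in common.

\noindent $(2)$\quad If $v\ge0$ is in the lattice of one--parameter subgroups of $\bA^N/\mu$, and $v\notin\bZ^N$, then $|v|'\ge3$.

\noindent $(3)$\quad $|v|-b(v)\ge\epsilon(v)+\frac23|v|'$. If at most two of $v_4,\dots,v_N$ are nonzero, then $|v|-b(v)=\epsilon(v)+|v|'$.
\end{lem}

\begin{proof}
Call a character {\it frequent}\/ if at least $3p\ell$ of $z_4,\dots,z_N$ have that character. If all frequent characters were trivial on a nontrivial subgroup of $\mu$, the fixed locus of this subgroup would have codimension at most $3+3(p\ell)^2$. By Lemma \ref{stab} its codimension is at least $n-\nu>h$, contrary to \eqref{large}. So the frequent characters generate the character group, whose order divides $p\ell$. Every character is thus a combination of frequent ones with coefficients between $0$ and $p\ell-1$, and (1) follows.

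A vector $v$ as in (2) defines a nonzero homomorphism from the character group to $\mathbb Q/\bZ$, which takes the character of $z_i$ to $v_i$. It is nonzero on some frequent character. So at least $3p\ell$ of $v_4,\dots,v_N$ are at least $1/(p\ell)$.

For (3), take a monomial of $\fa^2$ of order $v(\fa^2)$. We can correct its character to $\chi$ by any one of three monomials as in (1). One of these has order at most $|v|'/3$, and one has order zero if at most two of $v_4,\dots,v_N$ are nonzero. Finally, $b(v)\ge v(\fa^2)$ always.
\end{proof}

\begin{prop}\label{direct}
We have $\sigma_*\cF^{-1}=\pi_*(-F)$ and $R^2\sigma_*\cF^{-1}\cong\pi_*(-B|_\cC)$. The other higher direct images of $\cF^{-1}$ are zero.
\end{prop}

\begin{proof}
We apply Theorem \ref{known} (3) in a chart. Let $z^\alpha$ have character $-\chi$, and put
$$
\Omega=\{v\in\Delta:\langle\alpha,v\rangle+b(v)<0\},\qquad J=\{i:\alpha_i<0\}.
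$$
If $J$ is empty then so is $\Omega$, and $z^\alpha$ contributes to $H^0$. These monomials span $\pi_*(-F)$.

Suppose $J$ is not empty, and let $\Delta_J$ be the face of $\Delta$ with vertices in $J$. Since $b$ is concave and nonnegative, the complement of $\Omega$ is convex and contains the face opposite to $\Delta_J$. Moving away from that face along line segments gives a deformation retraction of $\Omega$ onto $\Omega\cap\Delta_J$. On $\Delta_J$ we have $\langle\alpha,v\rangle\le-|v|$. By Lemma \ref{charts} (3), $\Omega$ therefore contains all of $\Delta_J$, with one exception: if the chart is at a point of $\cC$ and $\alpha_1=\alpha_2=\alpha_3=-1$, then the single point $v_0=\frac14(1,1,2,0,\dots,0)$ is missing. The set $\Delta_J\setminus\{v_0\}$ is contractible unless $J=\{1,2,3\}$, in which case it retracts to the circle $\partial\Delta_J$.

So the only higher direct image is $R^2\sigma_*\cF^{-1}$. It is supported on the image $C$ of $\cC$ in $Z$. In a chart it has a basis indexed by the monomials of character $-\chi$ of the form
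\begin{equation}\label{basis}
\frac{z_4^{\alpha_4}\cdots z_N^{\alpha_N}}{y_1y_2t},\qquad\alpha_4,\dots,\alpha_N\ge0.
\end{equation}

Away from $C$ we now know that $R\sigma_*\cF^{-1}=\pi_*(-F)$. Restriction to the complement of $C$ thus gives a globally defined map
$$
R^2\sigma_*\cF^{-1}\longrightarrow\mathcal H^3_C(\pi_*(-F))=\pi_*\mathcal H^3_\cC(-F).
$$
In a chart this restriction replaces $\Omega$ by its intersection with $\{v_1v_2v_3=0\}$. For the monomials \eqref{basis}, that intersection retracts to the same circle. Hence the map is injective, and its image is spanned by the local cohomology classes \eqref{basis}. In other words, the image is the direct image of the subsheaf of $\mathcal H^3_\cC(-F)$ annihilated by $(y_1,y_2,t)$. This subsheaf is the twist of $-F|_\cC$ by the determinant of the normal bundle, and $-F+D_1+D_2-H=-B$.
\end{proof}

By Theorem \ref{known} (2) we may choose a projective resolution $Z''\to Z'$. We continue to write $\cF$ for the pullback of $\cF$ to $Z''$.

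\begin{prop}\label{discrep}
We have $(\omega_{Z''}\otimes\cF)^{\otimes e}\cong\cO_{Z''}(\Theta)$, where $\Theta$ is an effective divisor whose components are precisely the exceptional divisors of $Z''\to Z_0$.
\end{prop}

\begin{proof}
The canonical bundle of $\cZ$ is $K_\cP+H$. By \eqref{adjoint}, $e(K_\cZ+F)=-eH$, and this line bundle has the section $t^e$. On any smooth birational model over $Z'$, this gives a rational section of $(\omega\otimes\cF)^{\otimes e}$. Let $e\,a(E)$ be its order along a prime divisor $E$. If $E$ is a divisor on $Z_0$ then $a(E)=0$, since $\cC$ and the locus of nontrivial stabilizers have codimension at least two. We must show that $a(E)>0$ when $E$ is the zero section or is exceptional over $Z$.

This may be checked in a chart. It suffices to treat the toric divisors on a toric resolution of $Z'$, since a divisor which is exceptional over a smooth variety has positive discrepancy over it. For the toric divisor $E$ given by a primitive lattice vector $v$, we have
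$$
a(E)+1=v(t)+|v|-b(v).
$$
If $|v|'\ge3$, this is at least $2$ by Lemma \ref{charts} (3). Otherwise $v\in\bZ^N$ and $|v|'\le2$ by Lemma \ref{charts} (2), and so
$$
a(E)+1=v(t)+\epsilon(v)+|v|'.
$$
If $v(t)\ge1$, then either $\epsilon(v)\ge1$, or $(v_1,v_2,v_3)$ is a multiple of $(1,1,2)$ and $v(t)\ge2$. Either way $a(E)\ge1$. If $v(t)=0$, then $v(\fa^2)=0$ and $a(E)+1=|v|$. This is at least $2$ unless $v$ is a unit vector, and then $E$ is a divisor on $Z$ other than the zero section.
\end{proof}

Now let $s_1,\dots,s_r$ be coordinates on $\bA^r$, and put
$$
f=s_1f_1+\dots+s_rf_r,\qquad Q=k[W][s_1,\dots,s_r].
$$
Let $Y\subset Z''\times\bA^r$ be the zero locus of $f$, regarded as a section of $\cF$. Since $f_1,\dots,f_r$ generate $\cF$, the variety $Y$ is a vector bundle of rank $r-1$ over $Z''$. In particular it is smooth. Multiplication by $f$ maps $M\otimes_kQ$ into $A\otimes_kQ$, and we define
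$$
X=\Spec\,(A\otimes_kQ)/f(M\otimes_kQ).
$$
This is a divisor in $Z_0\times\bA^r$. We call its subvariety $\{\text{vertex}\}\times W\times\bA^r$ the {\it vertex locus}.

\begin{prop}\label{both}
In both cases, $X$ is a normal Cohen--Macaulay terminal variety with $eK_X\sim0$, and $\varphi:Y\to X$ is a projective resolution. Moreover $H^{2j+1}(Y,\cO_Y)\cong Q$ as a $Q$--module, and its support in $X$ is the vertex locus.
\end{prop}

\begin{proof}
Both $Z$ and $Z'$ have rational singularities. So $H^i(Z'',\cO_{Z''})=H^i(Z,\cO_Z)$. By Lemma \ref{vanish} (1), this is $A\otimes k[W]$ for $i=0$, and zero for $i>0$. In the same way, the only cohomology of $\pi_*(-F)$ on $Z$ is $M\otimes k[W]$, in degree zero. The projection formula, Proposition \ref{direct} and the Leray spectral sequence now give
$$
H^0(Z'',\cF^{-1})=M\otimes k[W],\qquad H^i(Z'',\cF^{-1})=H^{i-2}(\cC,-B)\quad\text{for }i>0.
$$
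From the exact sequence
$$
0\longrightarrow\cF^{-1}\xrightarrow{\ f\ }\cO_{Z''\times\bA^r}\longrightarrow\cO_Y\longrightarrow0
$$
we conclude that $H^0(Y,\cO_Y)$ is the coordinate ring of $X$, and that
$$
H^i(Y,\cO_Y)\cong H^{i-1}(\cC,-B)\otimes_kk[s_1,\dots,s_r]\quad\text{for }i>0.
$$
These modules are supported on the vertex locus, because $\cC$ lies in the zero section. The Koszul complex of $y_1,y_2$ on $\cP\times W$ resolves $-B|_\cC$ by the four line bundles of Lemma \ref{vanish} (2) and (3). It follows that $H^{2j}(\cC,-B)\cong k[W]$, and so $H^{2j+1}(Y,\cO_Y)\cong Q$.

Since $Y$ is a smooth variety, its ring of global functions is a normal domain. Thus $X$ is a normal variety. The morphism $\varphi$ is projective and birational, because $Z''\to Z_0$ is. The modules $A\otimes Q$ and $M\otimes Q$ are maximal Cohen--Macaulay, and $f$ is injective, so the depth lemma shows that $X$ is Cohen--Macaulay.

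By adjunction and Proposition \ref{discrep}, $eK_Y$ is linearly equivalent to the pullback $\Theta_Y$ of $\Theta$. The fibers of $X\to Z_0$ are hyperplanes in $\bA^r$, except over the images of the zero section and of the points with nontrivial stabilizer. These images have codimension at least three. So a subset of $Z_0$ of codimension at least two has inverse image of codimension at least two in $X$. Hence the components of $\Theta_Y$ are precisely the exceptional divisors of $\varphi$. Pushing forward gives $eK_X\sim0$, and then $K_Y-\varphi^*K_X=\Theta_Y/e$. Therefore $X$ is terminal.
\end{proof}

\begin{thm}\label{main}
Over every algebraically closed field of positive characteristic there is an affine Gorenstein terminal variety $X$ which admits a projective resolution, and which has the following property. For every resolution $\varphi:Y\to X$, there are $i,i'>0$ with
$$
R^i\varphi_*\cO_Y\ne0\qquad\text{and}\qquad R^{i'}\varphi_*\omega_Y\ne0.
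$$
Thus $X$ does not have rational singularities, and does not satisfy Grauert--Riemenschneider vanishing.
\end{thm}

\begin{proof}
Take $X$ as in Case G. By Proposition \ref{both} it is terminal and Cohen--Macaulay with $K_X\sim0$, so it is Gorenstein. By Theorem \ref{known} (1) we need only consider the resolution constructed above, and for this one $R^{2j+1}\varphi_*\cO_Y\ne0$.

Since $X$ is terminal, $\varphi_*\omega_Y=\omega_X$. If the higher direct images of $\omega_Y$ were zero, we would have $R\varphi_*\omega_Y=\omega_X$. As $X$ is Cohen--Macaulay, Grothendieck duality would then give $R\varphi_*\cO_Y=\cO_X$, a contradiction.
\end{proof}

\begin{rem}
A Gorenstein terminal singularity is pseudo--rational, so $X$ is pseudo--rational. Also, the composite $\omega_X=\varphi_*\omega_Y\to R\varphi_*\omega_Y\to\omega_X$ is the identity, so by duality $\cO_X\to R\varphi_*\cO_Y$ splits. In characteristic zero such a splitting implies rationality, by Kov\'acs's criterion \cite{Ko1}. That criterion therefore fails for Gorenstein varieties in every positive characteristic.
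\end{rem}

\begin{rem}
If the Rees algebra of a nonzero ideal of a local domain is Cohen--Macaulay, then the structure sheaf of the blow--up has no higher cohomology, \cite[Theorem 4.1]{Li}. So although $X$ is resolved by blowing up an ideal, no ideal which resolves it has a Cohen--Macaulay Rees algebra.
\end{rem}

\section{F--rationality}

We now show that in Case F the parameter ideals are tightly closed at the generic point of the vertex locus. The first lemma holds in both cases.

\begin{lem}\label{punctured}
The variety $X$ is strongly F--regular outside the vertex locus.
\end{lem}

\begin{proof}
Work in a chart at a point off the zero section. There $X$ is the quotient by $\mu$ of the hypersurface $f=0$. Direct summands of strongly F--regular rings are strongly F--regular, so it suffices to treat this hypersurface.

The sections $f_1,\dots,f_r$ generate the module of all functions of some character $\chi$. After an invertible linear change of $s_1,\dots,s_r$ over the local ring of invariants, we may assume that $f=\sum s_\lambda w_\lambda$, where the $w_\lambda$ are the minimal monomial generators of this module. If $\chi$ is trivial, the hypersurface is smooth. Otherwise, by Lemma \ref{charts} (1), we may assume that $w_1$ and $w_2$ are squarefree and relatively prime. Setting $s_3=\dots=s_r=0$ gives the hypersurface $s_1w_1+s_2w_2=0$, which is normal and toric, and hence F--rational. By Theorem \ref{known} (4), the hypersurface $f=0$ is strongly F--regular at the origin. It admits a positive grading, and so is strongly F--regular everywhere.
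\end{proof}

\begin{prop}\label{tight}
In Case F, the local ring $R$ of $X$ at the generic point of the vertex locus is F--rational.
\end{prop}

\begin{proof}
Let $\tau$ denote the linear coordinates on $W$, that is, the coefficients of $y_1$ and $y_2$. Let $K=k(\tau,s)$ be the fraction field of $Q$, and extend scalars to $K$ in $A$, $M$ and $S$. Setting $t=1$, we view $A$ as a subring of $S$ over which $S$ is finite, $M$ as an $A$--submodule of $S$, and $f$ as an element of $S$. Then $R$ is the localization of $A/fM$ at the vertex, and it is Cohen--Macaulay of dimension $n-1$. The maps
$$
H^{n-1}_\fm(R)\longrightarrow H^n_\fm(M)\longrightarrow\bigoplus_{m\in\bZ}H^n_\fm(S)_{mh-d}
$$
are injective, the first because $A$ is Cohen--Macaulay and the second by Lemma \ref{cohom} (2). Their composite is the natural map to $H^{n-1}_\fm(S/fS)\subset H^n_\fm(S)$, a module on which Frobenius acts by $\eta\mapsto f^{p-1}\eta^p$.

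By Lemma \ref{punctured} and Theorem \ref{known} (4), the image of $0^*$ is a finite dimensional $K$--subspace of $H^n_\fm(S)$ which is stable under this action. Suppose that it is not zero. Choose $\eta$ in it having a nonzero homogeneous component $\eta_0$ of the least possible degree, say $-n-a$. This degree is congruent to $-d$ modulo $h$, and $a\ge0$. By \eqref{numbers} we get $a\ge h-p+1$. We claim that $f^{p-1}\eta^p$ has a nonzero component in degree
$$
\rho=(p-1)(d+h)-p(n+a).
$$
Since $d+h<n$ we have $\rho<-n-a$, so the claim will contradict the choice of $\eta$.

Suppose that this component is zero. The monomials of degree $p-1$ in $s$ are linearly independent over $k(\tau,s^p)$, and the multinomial coefficients in the expansion of $f^{p-1}$ are nonzero. Hence the product of $\eta^p$ with any $p-1$ of the $f_\lambda$, repetitions allowed, has zero component in degree $\rho$. By our choice of the $f_\lambda$, this gives
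$$
(y_1y_2)^{p-1}g_1\cdots g_{p-1}\,\eta_0^p=0\qquad\text{for all }g_1,\dots,g_{p-1}\in H^0(\cP,B).
$$
Next we expand $(y_1y_2)^{p-1}$ in the variables $\tau$. The monomials that occur are linearly independent over $K^p$. It follows that $\eta_0^p$ is killed by every product of $p-1$ sections of $D_1$, $p-1$ sections of $D_2$, and $p-1$ sections of $B$.

If $\psi$ is a $\gamma$--invariant form of the appropriate degree, then $\psi^p$ is a section of $D_1$ or of $B$, and $\theta\psi^p$ is a section of $D_2$. In each of the three cases this degree is a multiple of $\ell$. Write $d+h=\ell+p\ell J$. We conclude that
\begin{equation}\label{killed}
\theta^{p-1}(\psi\eta_0)^p=0
\end{equation}
whenever $\psi$ is a product of $(p-1)J$ invariant forms of degree $\ell$ defined over $k$.

Let $w_1,\dots,w_n$ be a basis of linear eigenforms for $\gamma$. Some inverse monomial $1/(w_1\cdots w_n\,w^\beta)$ with $|\beta|=a$ occurs in $\eta_0$. A product of $\ell$ eigenforms with the same eigenvalue is invariant. Grouping the factors of $w^\beta$ into such products leaves fewer than $\ell^2$ of them unused. By \eqref{large},
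$$
a\ge h-p+1\ge(1-1/p)(d+h)+\ell^2\ge(p-1)\ell J+\ell^2.
$$
So we can choose $\psi$ as above dividing $w^\beta$, and then $\psi\eta_0\ne0$. Now write $\psi\eta_0$ in terms of inverse monomials in the original variables. All exponents in $(\psi\eta_0)^p$ are at most $-p$, and $\theta$ is a squarefree monomial. Hence $\theta^{p-1}(\psi\eta_0)^p\ne0$, contrary to \eqref{killed}.

This proves the claim. Therefore $0^*=0$, and $R$ is F--rational.
\end{proof}

\begin{thm}\label{frat}
Over every algebraically closed field of positive characteristic there is an affine variety which is both terminal and F--rational, and admits a projective resolution, but which neither has rational singularities nor satisfies Grauert--Riemenschneider vanishing.
\end{thm}

\begin{proof}
Take $X$ as in Case F. By Proposition \ref{tight} and Theorem \ref{known} (4), the generic point of the vertex locus has an F--rational affine neighborhood. By Proposition \ref{both} this neighborhood is terminal, and $R^{2j+1}\varphi_*\cO_Y$ is nonzero on it. The last assertion follows by duality, as in the proof of Theorem \ref{main}.
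\end{proof}

\begin{rem}
Our examples have very large dimension, and their singularities are not isolated. The varieties in Theorems \ref{main} and \ref{frat} are different. A variety which is both Gorenstein and F--rational is strongly F--regular, and we do not decide whether strongly F--regular varieties that admit a resolution have rational singularities. They do in dimension three, by \cite{BKR}.
\end{rem}

\end{document}
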